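\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\textup{(\arabic*)}}
\usepackage[colorlinks,linktocpage]{hyperref}

\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Ol}{\mathcal{O}}
\newcommand{\El}{\mathcal{E}}
\newcommand{\Ml}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{maintheorem}{Theorem}
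\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\title{Quotients of Cremona groups via resultants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cremona groups; normal subgroups; conic bundles; valuations; resultants}
\subjclass[2020]{14E07, 14E05}

\begin{document}

\begin{abstract}
Blanc, Lamy and Zimmermann proved that the Cremona group of rank $n\ge3$ over a subfield $\kk$ of $\C$ has a homomorphism to a direct sum of $|\kk|$ copies of $\Z/2$ which is surjective on birational dilatations. We give a short proof, based on an inequality for the resultant of two binary forms. It does not use the minimal model programme, Sarkisov links, the boundedness of Fano varieties or resolution of singularities, and it works over every field. As complements, we recover their theorems on conic bundles and on Jonqui\`eres maps.
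\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Normal subgroups of Cremona groups}

Let $\Bir_\kk(\p^n)$ be the Cremona group of rank $n$ over a field $\kk$, formed by the birational selfmaps of $\p^n$. In rank two this group is not simple, by Cantat and Lamy \cite{CL} for algebraically closed fields and by Lonjou \cite{Lonjou} in general. In higher rank the question, which goes back to Enriques, was settled for subfields of $\C$ by Blanc, Lamy and Zimmermann. Our purpose is to give an elementary proof of their result \cite[Theorem~A]{BLZ}, which is the case $\kk\subseteq\C$ of the following statement.

\begin{maintheorem}\label{thm:A}
Let $\kk$ be any field and let $n\ge3$. There are a set $I$ of cardinality $\max(|\kk|,\aleph_0)$ and a group homomorphism
\[
\Bir_\kk(\p^n)\longrightarrow\bigoplus_I\Z/2
\]
which is already surjective on the subgroup of dilatations
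\[
(x_1,\dots,x_n)\longmapsto(\alpha x_1,x_2,\dots,x_n),\qquad \alpha\in\kk(x_2,\dots,x_n)^*.
\]
Consequently $\Bir_\kk(\p^n)$ is neither perfect nor simple.
\end{maintheorem}

The proof is effective. If the polynomial $\alpha$ defines a smooth hypersurface of $\p^{n-1}$ of degree greater than $8n$, then the corresponding dilatation has non-zero image.

\subsection{Earlier approaches}

The proof in \cite{BLZ} starts from the Sarkisov programme \cite{HM}, describes the relations between Sarkisov links, and controls these relations with Birkar's boundedness theorem \cite{Birkar}. The same description of relations underlies the further quotients found in \cite{BY,Zikas,BSY}. For surfaces over non-closed perfect fields, Schneider \cite{Schneider} obtained an analogue of Theorem~\ref{thm:A} by a direct study of two-dimensional links.

Lin and Shinder \cite{LS} introduced a much lighter construction, which counts the birational types of contracted divisors and was recast by Genevois, Lonjou and Urech \cite{GLU}. Together with suitable examples, it proves non-simplicity for $n\ge4$ in characteristic zero, for $n\ge5$ over infinite fields, and for $n=3$ over some non-closed fields. It does not give Theorem~\ref{thm:A}. Indeed, it vanishes on $\Bir_\C(\p^3)$, and in every dimension it vanishes on dilatations, because these are products of two involutions and the target is torsion-free. We know of no earlier proof of Theorem~\ref{thm:A} in positive characteristic.

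\subsection{Conic bundles and generators}

Applied to conics without a rational point, our argument also gives \cite[Theorems~B and~C]{BLZ}. This is done in Section~\ref{sec:complements}, on which Theorem~\ref{thm:A} does not depend.

\begin{maintheorem}\label{thm:B}
Let $X\to B$ be a dominant morphism of geometrically irreducible varieties over $\kk\subseteq\C$, with $\dim B\ge2$, whose generic fibre is a smooth conic. Then some homomorphism $\Bir_\C(X)\to\bigoplus_\Z\Z/2$ is surjective on the subgroup $\Bir_\kk(X/B)$ of maps over $B$ defined over $\kk$.
\end{maintheorem}

\begin{maintheorem}\label{thm:C}
Let $\kk\subseteq\C$, let $n\ge3$, and let $S\subset\Bir_\kk(\p^n)$ satisfy $|S|<|\kk|$. Then some subgroup of index two in $\Bir_\kk(\p^n)$ contains $S$, the linear maps and the Jonqui\`eres maps.
\end{maintheorem}

We do not reprove the statements of \cite[Theorems~D and~E]{BLZ} on Sarkisov links and free products.

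\subsection{Overview of the proof}

We work with a function field $K$ and the group $G=\Aut_\kk(K)$. This is the opposite of the group of birational maps, which makes no difference for abelian quotients. A \emph{ruling} is a subfield $L$ with $K=L(x)$ for some transcendental $x$. A \emph{marking} $(L,v)$ is a ruling together with the valuation of a sufficiently positive hypersurface in a model of $L$ (Definition~\ref{def:marking}). Let $\Ml$ be the set of markings, and let $[L,v]$ denote the generator of $\bigoplus_{\Ml/G}\Z/2$ indexed by the orbit of $(L,v)$.

\begin{maintheorem}\label{thm:D}
Let $K$ be a function field of dimension $n\ge3$ over an algebraically closed field. There is a homomorphism $\Phi\colon G\to\bigoplus_{\Ml/G}\Z/2$ with the following properties, for every ruling $L$ and every $g\in G$.
\begin{enumerate}
\item\label{D1} If $g(L)=L$, then $\Phi(g)$ is a sum of generators of the form $[L,v]$.
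\item\label{D2} If $g\in\Aut_L(K)\simeq\PGL_2(L)$, then $\Phi(g)=\sum_v v(\det g)\,[L,v]$, where $v$ runs over the valuations such that $(L,v)$ is a marking.
\end{enumerate}
\end{maintheorem}

The signature of a permutation can be defined without a presentation of the symmetric group: one orders every pair and counts the pairs whose order changes. We proceed in the same way, with markings in place of pairs. Over a marking $(L,v)$, a linear system $V$ may single out an extension of $v$ to $K$, which we call its \emph{barycentre}. Roughly speaking, this is the model of $\p^1_L$ over the valuation ring on which all base-points of $V$ have multiplicity less than half the degree. Two extensions of $v$ differ by a parity, and $\Phi(g)$ adds up the parities between the barycentres of $V$ and $gV$.

The point is to show that this sum is finite. An estimate for resultants (Lemma~\ref{lem:local}) implies that a ruling $L$ can contribute only if the pair of degrees of $V$ and $gV$ on its generic fibre is minimal among all rulings (Proposition~\ref{pro:global}). A subset of $\N^2$ has only finitely many minimal elements.

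Several ingredients have a history. Marked conic bundles, their parity and the formula in \ref{D2} come from \cite{BLZ}. Proposition~\ref{pro:global} is modelled on Sarkisov's rigidity theorem for conic bundles with $4K_B+\Delta$ effective \cite{Sarkisov}, the marking playing the role of the discriminant $\Delta$. The quadratic estimate in Lemma~\ref{lem:local} belongs to the method of maximal singularities, as in Pukhlikov's proof of that theorem \cite{Pukhlikov}. Minimising a resultant over the models of $\p^1$ is familiar from arithmetic dynamics \cite{Rumely}, and the trees formed by these models are used for plane Jonqui\`eres groups in \cite{LPU}. Finally, the homomorphisms of \cite{LS,GLU} also arise from data that each group element changes in finitely many places.

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:construction} the field $\kk$ is algebraically closed, of any characteristic, and $K$ is the function field of a variety of dimension $n\ge3$. All subfields contain $\kk$.

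\subsection{Valuations}

By a \emph{valuation} of a function field we always mean the order of vanishing $w=\ord_E$ along a prime divisor $E$ of a normal model. For a non-zero rational form $\omega$ of top degree, $w(\omega)$ is its order along $E$. For a non-zero finite-dimensional $\kk$-subspace $V$ of the field, we put $w(V)=\min_{f\in V}w(f)$. If $w$ has a centre on a smooth model $Y$ and $D$ is a divisor on $Y$, then $w(D)$ is the value of $w$ on a local equation of $D$. The \emph{discrepancy} of $w$ is $a_Y(w)=w(\omega)-w(\dv_Y\omega)$.

We use two classical facts of Zariski and Abhyankar, valid in all characteristics (see \cite[Lemma~2.45]{KM}). First, the restriction of $w$ to a subfield is either trivial or equal to $eu$, for a valuation $u$ and an integer $e\ge1$. Secondly, if we repeatedly blow up the centre of $w$, starting from $Y$, then the centre becomes a divisor after a finite number $N\ge0$ of steps.

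Let $Z_1,\dots,Z_N$ be the centres that are blown up. Shrinking at each step, we may assume that they are smooth. Let $e_i\ge1$ be the value of $w$ on the ideal of $Z_i$, which is also its value on the $i$-th exceptional divisor. The formulas for a single blow-up give
\begin{equation}\label{eq:chain}
a_Y(w)=\sum_i(\operatorname{codim}Z_i-1)\,e_i,\qquad w(D)=\sum_i\mu_ie_i .
\end{equation}
Here $D$ is an effective divisor none of whose components defines $w$, and $\mu_i$ is the multiplicity along $Z_i$ of its strict transform.

\begin{lemma}\label{lem:chain}
Keep the above notation.
\begin{enumerate}
\item\label{ruled} If $N\ge1$, then the residue field of $w$ is ruled, that is, it is the function field of a product $Z\times\p^1$.
\item\label{mult} If $D\subset Y$ is a prime divisor of multiplicity at most $\mu$ at every point and $w\ne\ord_D$, then $w(D)\le\mu\sum_ie_i\le\mu\, a_Y(w)$.
\end{enumerate}
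\end{lemma}

\begin{proof}
The last exceptional divisor is a projective bundle, which gives \ref{ruled}. The sequence $(\mu_i)$ is non-increasing, so \ref{mult} follows from \eqref{eq:chain}.
\end{proof}

\subsection{Rulings and degrees}

Let $L$ be a ruling, write $K=L(x)$, and let $\eta$ be a non-zero form of top degree on $L$. Let $V\subset K$ be a non-zero finite-dimensional subspace. There is $h\in K^*$, unique up to $L^*$, such that $hV$ consists of polynomials of $L[x]$ with no common factor. We denote by $\deg_LV$ the largest of their degrees. If $1\in V\not\subset L$, then $\deg_LV\ge1$.

The valuations $w$ of $K$ that are trivial on $L$ correspond to the closed points of $\p^1_L$, and they satisfy
\begin{equation}\label{eq:horizontal}
w(\dd x\wedge\eta)=2\min(0,w(x)),\qquad w(hV)=\deg_LV\cdot\min(0,w(x)).
\end{equation}
We write $\int_L\varphi(w)$ for the sum of a finitely supported function $\varphi$ over these closed points, each weighted by its degree over $L$. For every $f\in K^*$ and every non-zero form $\omega$ of top degree on $K$ we then have
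\begin{equation}\label{eq:degrees}
\int_Lw(f)=0,\qquad\int_Lw(\omega)=-2,\qquad\int_Lw(V)=-\deg_LV.
\end{equation}
In particular $\deg_L$ does not depend on $x$, and is additive on products of subspaces.

If $D$ is a divisor on a smooth projective model $B$ of $L$ and $w$ is a valuation of $K$, we put $w(D)=e\,u(D)$ if $w|_L=eu$, and $w(D)=0$ if $w|_L$ is trivial.

\begin{lemma}\label{lem:ample}
If $D$ is ample and $L'\ne L$ is another ruling, then $\int_{L'}w(D)>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:degrees} the sum depends only on the linear equivalence class of $D$. After taking a multiple, we may thus assume that $D$ is effective and very ample. Then $A=H^0(B,D)\subset L$ contains $1$ and generates $L$, and $w(D)=-w(A)$. The field $L$ is algebraically closed in $K$ and has the same transcendence degree as $L'$, so $L\not\subset L'$. Hence $\int_{L'}w(D)=\deg_{L'}A\ge1$.
\end{proof}

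\section{Resultants and barycentres}\label{sec:local}

In this section we fix a ruling $L$, a form $\eta$ as above, and a subspace $V$ of degree $d=\deg_LV\ge1$.

\subsection{Barycentres and parity}

For a valuation $u$ of $L$, let $\El(L,u)$ be the set of valuations of $K$ whose restriction to $L$ is exactly $u$. It contains the \emph{Gauss valuation} $w_0(\sum c_ix^i)=\min u(c_i)$.

Choose $f_1,f_2\in V$ such that $hf_1$ and $hf_2$, viewed as binary forms of degree $d$, have non-zero resultant $R\in L$. A general pair has this property. For every valuation $w$ of $K$, put
\begin{equation}\label{eq:lambda}
\lambda_V(w)=w(\dd x\wedge\eta)-\frac2d\,w(hV)+\frac1{d^2}\,w(R).
\end{equation}
This does not depend on $h$, because $R$ has degree $2d$ in the coefficients of the two forms. It does not depend on $x$ either. Indeed, if $x'=(\alpha x+\beta)/(\gamma x+\delta)$ has determinant $\tau\in L^*$, then
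\begin{equation}\label{eq:change}
\dd x'\wedge\eta=\frac{\tau}{(\gamma x+\delta)^2}\,\dd x\wedge\eta,\qquad h'=\frac h{(\gamma x+\delta)^d},\qquad R'=\tau^{-d^2}R.
\end{equation}
A change of $\eta$, $f_1$ or $f_2$ adds a constant to the restriction of $\lambda_V$ to $\El(L,u)$. So the following notions involve no choices, and are compatible with the action of $G$.

\begin{definition}
A valuation $w\in\El(L,u)$ is the \emph{barycentre} of $V$ over $(L,u)$ if $\lambda_V(w)<\lambda_V(w')$ for every other $w'\in\El(L,u)$. The barycentre need not exist. The \emph{parity} of two elements $w,w'\in\El(L,u)$ is
\[
\eps(w,w')=w(\dd x\wedge\eta)-w'(\dd x\wedge\eta)\in\Z/2.
\]
\end{definition}

\subsection{The local inequality}

\begin{lemma}\label{lem:local}
Let $w$ be a valuation of $K$ and $u$ a valuation of $L$.
\begin{enumerate}
\item\label{L1} If $w|_L$ is trivial, then $\lambda_V(w)=0$.
\item\label{L2} If $w|_L=eu$, then $\lambda_V(w)\ge e\,u(\eta)$. If moreover $w$ is not the barycentre of $V$ over $(L,u)$, then $\lambda_V(w)\ge e\,u(\eta)+e/4$.
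\item\label{L3} If $u(R)=0$ and $w_0(hV)=0$, then the Gauss valuation $w_0$ is the barycentre of $V$ over $(L,u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion~\ref{L1} follows from \eqref{eq:horizontal}.

Let $\Ol_u$ be the valuation ring of $u$, and let $P$ be the projective line over $\Ol_u$ with coordinate $x$. This regular scheme of dimension two is a localisation of a smooth model of $K$, and $w_0$ is the order along its closed fibre $E_0$. Scale $h$ so that $w_0(hV)=0$. Then $hV$ is a linear system on $P$ without fixed component. For each closed point $q$ of $P$, proper or infinitely near, write the multiplicity of this system at $q$ as $d\theta_q$. We claim that
\begin{equation}\label{eq:noether}
u(R)\ge d^2\sum_q\theta_q^2 .
\end{equation}
The resultant is a polynomial map from $V\times V$ to a finite-dimensional subspace of $L$, so $u(R)$ is smallest when $(f_1,f_2)$ is general, and it suffices to treat that case. The two corresponding curves on $P$ then have multiplicity $d\theta_q$ at every base-point $q$. The length of their intersection over $\Ol_u$ is the length of the cokernel of the Sylvester matrix, namely $u(R)$. By Max Noether's formula, this length is at least the sum over all $q$ of the products of the two multiplicities. This proves \eqref{eq:noether}.

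Assume that $w|_L=eu$, and let $q_1,\dots,q_N$ be the points blown up to reach $w$ from $P$. They determine $w$. Put $e_q=e_i$ if $q=q_i$, and $e_q=0$ for all other $q$. A uniformiser of $u$ vanishes at each $q_i$, so $0\le e_q\le e$. The divisor of $\dd x\wedge\eta$ on $P$ is $u(\eta)E_0-2\{x=\infty\}$. Applying \eqref{eq:chain} to this form and to a general member of $hV$, we get
\begin{equation}\label{eq:vertical}
\begin{aligned}
w(\dd x\wedge\eta)&=e\,u(\eta)+2\min(0,w(x))+\textstyle\sum_qe_q,\\
w(hV)&=d\min(0,w(x))+d\textstyle\sum_qe_q\theta_q .
\end{aligned}
\end{equation}
Therefore
\begin{equation}\label{eq:exact}
\lambda_V(w)=e\,u(\eta)+\frac{e\,u(R)}{d^2}+\sum_qe_q(1-2\theta_q).
\end{equation}
Under the hypothesis of \ref{L3}, all $\theta_q$ vanish by \eqref{eq:noether}. Then $\lambda_V(w)=\lambda_V(w_0)+N$ on $\El(L,u)$, which proves \ref{L3}.

In general, we insert \eqref{eq:noether} in \eqref{eq:exact} and complete the square:
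\begin{equation}\label{eq:square}
\lambda_V(w)-e\,u(\eta)\ \ge\ \sum_qe\Bigl(\theta_q-\frac{e_q}e\Bigr)^2+\sum_qe_q\Bigl(1-\frac{e_q}e\Bigr).
\end{equation}
All terms on the right are non-negative, whence the first inequality of \ref{L2}. Suppose now that $w$ is not the barycentre. We show that one of the two sums is at least $e/4$.

If $e=1$, there is $w'\ne w$ in $\El(L,u)$ with $\lambda_V(w')\le\lambda_V(w)$. By \eqref{eq:exact}, the numbers $e'_q$ attached to $w'$ satisfy $\sum_q(e'_q-e_q)(1-2\theta_q)\le0$. So there is a point $q$ with $e'_q\neq e_q$ whose term is non-positive. As $e_q,e'_q\in\{0,1\}$, either $e_q=0$ and $\theta_q\ge\frac12$, or $e_q=1$ and $\theta_q\le\frac12$. This point contributes at least $\frac14$ to the first sum.

If $e\ge2$, put $e_0=e$, and let $E_i$ be the exceptional curve of $q_i$. Then $w(E_i)=e_i$ for $0\le i\le N$, and $e_N=1$. Let $i$ be the last index with $e_i>e/2$, so that $i<N$. Lemma~\ref{lem:chain}\ref{mult}, applied to the smooth divisor $E_i$, gives $\sum_{j>i}e_j\ge e_i$. The second sum is therefore at least $\frac12\sum_{j>i}e_j>e/4$.
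\end{proof}

\section{Construction of the group homomorphism}\label{sec:construction}

\subsection{Markings}

\begin{definition}\label{def:marking}
A \emph{marking} is a pair $(L,v)$, where $L$ is a ruling and $v=\ord_\Gamma$ for a prime divisor $\Gamma$ on some smooth projective model $B$ of $L$, such that $\Gamma$ is not ruled, $\Gamma$ has multiplicity at most $2$ at every point, and $8K_B+\Gamma$ is ample.
\end{definition}

The group $G$ acts on the set $\Ml$ of markings. By Lemma~\ref{lem:chain}\ref{ruled}, the valuation of a marking is given by a prime divisor on \emph{every} smooth projective model of $L$. Double points are allowed only for the sake of Section~\ref{sec:complements}.

\begin{example}\label{ex:smooth}
If $B=\p^{n-1}$, every smooth hypersurface $\Gamma$ of degree greater than $8n$ gives a marking. It is irreducible because $n\ge3$, and it is not ruled because it carries a non-zero regular form of top degree.
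\end{example}

A \emph{system} is a finite-dimensional subspace of $K$ that contains $1$ and generates the field $K$. It has positive degree for every ruling. We say that a marking \emph{separates} two systems, unless both have a barycentre over it and the two barycentres are equal.

\subsection{The global inequality}

\begin{proposition}\label{pro:global}
If a marking $(L,v)$ separates the systems $V_1$ and $V_2$, then every ruling $L'\ne L$ satisfies
\[
\frac{\deg_{L'}V_1}{\deg_LV_1}+\frac{\deg_{L'}V_2}{\deg_LV_2}>2 .
\]
\end{proposition}

\begin{proof}
Take $B$ and $\Gamma$ as in Definition~\ref{def:marking}, put $K_B=\dv_B\eta$, and form $\lambda_{V_1}$ and $\lambda_{V_2}$ with respect to $L$ and $\eta$. We claim that every valuation $w$ of $K$ satisfies
\begin{equation}\label{eq:pointwise}
\lambda_{V_1}(w)+\lambda_{V_2}(w)\ge2\,w(K_B)+\tfrac14\,w(\Gamma).
\end{equation}
We use Lemma~\ref{lem:local}. If $w|_L$ is trivial, both sides vanish. If $w|_L=eu$ with $u\ne v$, the left side is at least $2e\,u(\eta)=2w(K_B)+2e\,a_B(u)$, and $2e\,a_B(u)\ge w(\Gamma)\ge0$ by Lemma~\ref{lem:chain}\ref{mult}. If $w|_L=ev$, then for at least one of the two systems $w$ is not the barycentre. The left side is then at least $2e\,v(\eta)+e/4$, which equals the right side.

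We now apply $\int_{L'}$ to \eqref{eq:pointwise}. By \eqref{eq:lambda} and \eqref{eq:degrees},
\[
\int_{L'}\lambda_{V_i}(w)=-2+2\,\frac{\deg_{L'}V_i}{\deg_LV_i},
\]
whereas $\int_{L'}w(8K_B+\Gamma)>0$ by Lemma~\ref{lem:ample}.
\end{proof}

\begin{corollary}\label{cor:finite}
Two systems $V_1,V_2$ are separated by only finitely many markings.
\end{corollary}

\begin{proof}
To each ruling $L$ with a separating marking, attach the point $(\deg_LV_1,\deg_LV_2)$ of $\N^2$. By Proposition~\ref{pro:global}, distinct such rulings give incomparable points for the product order. If $(a,b)$ is one of these points, any other lies in one of the first $a$ columns or the first $b$ rows, and each column or row contains at most one. So there are finitely many such rulings.

Fix one of them, together with a coordinate $x$ and a smooth projective model $B$. Its markings are given by prime divisors of $B$. Over all but finitely many prime divisors of $B$, Lemma~\ref{lem:local}\ref{L3} shows that the Gauss valuation is the barycentre of both systems.
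\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}

Call \emph{selection} a map $s$ that assigns to each marking $m$ an element $s(m)\in\El(m)$, in such a way that, for some system $V$, the valuation $s(m)$ is the barycentre of $V$ over $m$ whenever this barycentre exists. Every system has a selection. If $s$ is a selection for $V$, then $gs\colon m\mapsto g\cdot s(g^{-1}m)$ is a selection for $gV$.

By Corollary~\ref{cor:finite}, two selections $s,s'$ differ at finitely many markings, so we can define
\[
c(s,s')=\sum_{m\in\Ml}\eps\bigl(s(m),s'(m)\bigr)\,[m]\ \in\ \bigoplus_{\Ml/G}\Z/2 .
\]
We have $c(s,s'')=c(s,s')+c(s',s'')$ and $c(gs,gs')=c(s,s')$. It follows that $\Phi(g)=c(s,gs)$ does not depend on $s$, and that
\[
\Phi(gg')=c(s,gs)+c(gs,gg's)=\Phi(g)+\Phi(g').
\]

Assume that $g(L)=L$. Take a system $V_0$ and a finite-dimensional subspace $A\subset L$ that contains $1$ and generates $L$. Put $V=V_0A^r$, where $r=\deg_LV_0$. Then $\deg_LV=r\le\deg_{L'}V$ for every ruling $L'$, and the same holds for $gV$. By Proposition~\ref{pro:global}, with the roles of $L$ and $L'$ exchanged, no marking of a ruling $L'\ne L$ separates $V$ and $gV$. Computing $\Phi(g)$ with a selection $s$ for $V$ gives \ref{D1}.

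If $g$ is the identity on $L$, it fixes every marking $(L,v)$. Writing $w_v=s(L,v)$, we obtain
\begin{equation}\label{eq:fibrewise}
\Phi(g)=\sum_v\eps(w_v,gw_v)\,[L,v].
\end{equation}
By the first formula of \eqref{eq:change}, $\eps(w_v,gw_v)$ is the class of $v(\det g)$. This gives \ref{D2}.\qed

\section{Image of the group homomorphism}\label{sec:image}

\subsection{Counting orbits of markings}

It remains to see that there are enough orbits.

\begin{lemma}\label{lem:linear}
Let $L$ be a ruling with model $B=\p^{n-1}$, and let $\Gamma_1,\Gamma_2\subset B$ satisfy the conditions of Definition~$\ref{def:marking}$. If the two markings lie in the same orbit, then $\Gamma_1$ and $\Gamma_2$ are projectively equivalent.
\end{lemma}

\begin{proof}
Put $v_i=\ord_{\Gamma_i}$. Consider the rational bicanonical forms $\xi$ on $L$ such that $v_i(\xi)\ge-1$ and $u(\xi)\ge0$ for every valuation $u\ne v_i$. They make up exactly $H^0(B,2K_B+\Gamma_i)$, because an element of this space satisfies $u(\xi)\ge2a_B(u)-u(\Gamma_i)\ge0$ by Lemma~\ref{lem:chain}\ref{mult}. An automorphism of $L$ sending $v_1$ to $v_2$ therefore identifies two very ample linear systems on $B$, and so is an automorphism of $B$.
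\end{proof}

\begin{lemma}\label{lem:cover}
Let $\kk$ be an infinite subfield of a field $\kk'$. A union of fewer than $|\kk|$ proper closed subsets of $\mathbb A^r_{\kk'}$ does not contain $\kk^r$.
\end{lemma}

\begin{proof}
Choose a non-zero polynomial vanishing on each subset. Each of these becomes identically zero for only finitely many values of the first variable. So some value in $\kk$ leaves all of them non-zero, and we conclude by induction on $r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

Let $\kk$ be any field. We apply Theorem~\ref{thm:D} to $K=\bar\kk(x_1,\dots,x_n)$ and to the ruling $L=\bar\kk(x_2,\dots,x_n)$, with model $\p^{n-1}$. Let $I\subseteq\Ml/G$ be the set of orbits of the markings $(L,\ord_\Gamma)$, where $\Gamma$ is a smooth hypersurface of degree greater than $8n$ defined over $\kk$ (Example~\ref{ex:smooth}). We restrict $\Phi$ to $\Bir_\kk(\p^n)$ and project to $\bigoplus_I\Z/2$.

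Let $\alpha\in\kk[x_2,\dots,x_n]$ be an equation of such a hypersurface $\Gamma$. The dilatation by $\alpha$ has determinant $\alpha$, whose divisor is $\Gamma$ minus a multiple of a hyperplane. The hyperplane is ruled, so it is not a marking. By Theorem~\ref{thm:D}\ref{D2} the dilatation is sent to $[L,\ord_\Gamma]$. Hence the dilatations map onto $\bigoplus_I\Z/2$.

Clearly $|I|\le\max(|\kk|,\aleph_0)$. By Lemma~\ref{lem:linear}, the Fermat hypersurfaces of degrees $D>8n$ invertible in $\kk$ show that $I$ is infinite. If $\kk$ is uncountable, fix one such $D$. The space of forms of degree $D$ in $n$ variables has dimension at least $\binom{D+2}2>n^2$. So every $\GL_n(\bar\kk)$-orbit lies in a proper closed subset, and so does the set of singular forms. Lemmas~\ref{lem:linear} and~\ref{lem:cover} now give $|I|\ge|\kk|$.\qed

\section{Complements}\label{sec:complements}

\subsection{Conics without a rational point}

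In this section the ground field is $\C$, and we allow a ruling to be any subfield $L$ such that $K$ is the function field of a smooth conic over $L$. For a marking $(L,v)$ we require in addition that this conic extends to a smooth conic over $\Ol_v$.

\begin{proposition}\label{pro:conics}
With these definitions there is still a homomorphism $\Phi$ satisfying Theorem~$\ref{thm:D}\ref{D1}$ and formula \eqref{eq:fibrewise}, and Lemma~$\ref{lem:linear}$ still holds.
\end{proposition}

\begin{proof}
The first two formulas of \eqref{eq:degrees} hold on any smooth conic, and we take the third as the definition of $\deg_L$. Lemmas~\ref{lem:ample} and~\ref{lem:linear} are unaffected. We have to extend Section~\ref{sec:local}, which we do by splitting the conic.

Over a finite Galois extension of $L$ that splits the conic, choose $x$ and $h$ as before and form
\[
\Theta=R\,(hf_1)^{-2d}\,(\dd x\wedge\eta)^{\otimes d^2}.
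\]
By \eqref{eq:change} this pluricanonical form is independent of $x$ and $h$. Hence it is defined over $K$ and independent of the extension. We put
\[
\lambda_V(w)=\frac1{d^2}\,w(\Theta)+\frac2d\bigl(w(f_1)-w(V)\bigr),
\]
which agrees with \eqref{eq:lambda} in the split case, and we define barycentres as before.

Let $u$ be a valuation of $L$. In a diagonal equation of the conic, two coefficients have values of the same parity under $u$. So the conic has an equation
\begin{equation}\label{eq:conic}
T_0^2-bT_1^2=aT_2^2
\end{equation}
with $u(b)$ even. Put $\tilde L=L(\sqrt b)$ and $\tilde K=K(\sqrt b)$. Then $\tilde K=\tilde L(x)$, where $x=(T_0+\sqrt b\,T_1)/T_2$. The valuation $u$ is unramified in $\tilde L$, and every $w$ whose restriction to $L$ is trivial or a multiple of $u$ is unramified in $\tilde K$. Extending them thus preserves orders of forms and the value of $\lambda_V$. If $\tilde u$ extends $u$, the restriction map $\El(\tilde L,\tilde u)\to\El(L,u)$ is surjective, because the extensions of $u$ are conjugate. So a barycentre restricts to a barycentre, and assertions \ref{L1} and \ref{L2} of Lemma~\ref{lem:local} descend from $\tilde K$ to $K$. One equation \eqref{eq:conic} serves for all but finitely many prime divisors of a model of $L$. By assertion \ref{L3} for $\tilde K$, two systems therefore still have a common barycentre over all but finitely many of these divisors.

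Finally, let $(L,v)$ be a marking and let $P$ be a smooth conic over $\Ol_v$ extending the given one. Put $\eps(w,w')=a_P(w)-a_P(w')\in\Z/2$. The unramified base change to $\Ol_{\tilde v}$ preserves discrepancies and turns $P$ into a projective line. By \eqref{eq:vertical},
\begin{equation}\label{eq:lift}
\eps(w,w')=\eps(\tilde w,\tilde w')\quad\text{for all lifts }\tilde w,\tilde w'\in\El(\tilde L,\tilde v).
\end{equation}
Hence $\eps$ does not depend on $P$. The arguments of Section~\ref{sec:construction}, up to \eqref{eq:fibrewise}, now apply without change.
\end{proof}

The dilatations are replaced by rotations of the conic. Suppose that $b$ is not a square in $L$, and let $\sigma$ be the involution of $\tilde K/K$, so that $\sigma x=a/x$. For $z\in\tilde L^*$, the $\tilde L$-automorphism $x\mapsto(z/\sigma z)\,x$ of $\tilde K$ commutes with $\sigma$. It restricts to an element $g_z\in\Aut_L(K)$. By \eqref{eq:lift}, every marking $(L,v)$ with $v(b)$ even satisfies
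\begin{equation}\label{eq:rotation}
\eps(w_v,g_zw_v)=\tilde v(z/\sigma z)\bmod2 .
\end{equation}
This agrees with Floris's description of the homomorphism of \cite{BLZ} by means of the spinor norm \cite{Floris}.

\subsection{Proof of Theorem~\ref{thm:B}}

Put $K=\C(X)$ and $L=\C(B)$, and write the generic fibre in the form \eqref{eq:conic} with $a,b\in\kk(B)^*$. We may assume that $b$ is not a square in $L$. Indeed, we can replace $b$ by any non-zero value of the form $bT_1^2+aT_2^2$ over $\kk(B)$, so there is a problem only if $a$ and $b$ are both squares in $L$. In that case write $-a/b=\rho^2$, choose $t\in\kk(B)$ with $t-\rho$ non-constant, and add to $t$ a general element of $\kk$. Then $bt^2+a=b(t-\rho)(t+\rho)$ has a simple zero and is not a square.

Choose the model $B$ smooth and projective over $\kk$, and such that the union $\Delta$ of the prime divisors along which $b$ has odd order is smooth. This is achieved by making $\Delta$ a simple normal crossing divisor and then blowing up the intersections of pairs of its components. The normalisation $\pi\colon\tilde B\to B$ of $B$ in $\tilde L$ is then smooth.

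Let $A$ be a large multiple of an ample divisor defined over $\kk$, and let $\tilde\Gamma=\pi^*A+\dv z$ be a general member of $|\pi^*A|$, with $z\in\kk(\tilde B)$. It is smooth, geometrically irreducible and distinct from $\sigma\tilde\Gamma$. So $\Gamma=\pi(\tilde\Gamma)\sim2A$ is birational to $\tilde\Gamma$. It has multiplicity at most $2$, because $\pi^*\Gamma=\tilde\Gamma+\sigma\tilde\Gamma$, and it is not a zero or a pole of $a$ or $b$. By adjunction, the geometric genus of $\tilde\Gamma$ tends to infinity with $A$. Thus $(L,\ord_\Gamma)$ is a marking.

Since $\dv(z/\sigma z)=\tilde\Gamma-\sigma\tilde\Gamma$, formulas \eqref{eq:fibrewise} and \eqref{eq:rotation} show that $g_z\in\Bir_\kk(X/B)$ satisfies
\begin{equation}\label{eq:gz}
\Phi(g_z)=[L,\ord_\Gamma]+(\text{generators given by components of }\Delta).
\end{equation}
Choose infinitely many such $\Gamma$, with geometric genera that are pairwise distinct and larger than those of the components of $\Delta$. Projecting to the corresponding factors proves the theorem.\qed

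\subsection{Proof of Theorem~\ref{thm:C}}

In the preceding construction take $B=\p^{n-1}$, with affine coordinates $y_1,\dots,y_{n-1}$, and
\[
a=y_1,\qquad b=1+y_1y_2+\sum_{i\ge3}y_i^2 .
\]
Equation \eqref{eq:conic} can be solved for $y_2$, so this conic bundle is rational over $\kk$, and we identify $K$ with $\C(\p^n)$. Here $\Delta$ is the smooth quadric $b=0$. The function $y_1$ has a simple pole on $\Delta$, so it is not a square there. Hence $\ord_\Delta(T_0^2-y_1T_2^2)$ is finite and even for all $(T_0,T_2)\neq(0,0)$ in $L^2$, and the conic has no $L$-point. A Jonqui\`eres map preserves the ruling given by the lines through a point, which therefore is not in the orbit of $L$. By Theorem~\ref{thm:D}\ref{D1}, as extended in Proposition~\ref{pro:conics}, its image involves no generator $[L,v]$. Moreover $\Phi$ vanishes on the perfect group $\PGL_{n+1}(\C)$.

As $\Delta$ is ruled, \eqref{eq:gz} reads $\Phi(g_z)=[L,\ord_\Gamma]$. Take $A$ so large that $H^0(\tilde B,\pi^*A)$ has dimension greater than $n^2$. The divisor $\Gamma$ determines $z$ up to scalars and $\sigma$. By Lemma~\ref{lem:linear}, the general sections $z$ that yield a given generator thus lie in a closed subset of dimension at most $n^2$. By Lemma~\ref{lem:cover}, the sections defined over $\kk$ yield $|\kk|$ distinct generators. Fewer than $|\kk|$ generators occur in the elements of $\Phi(S)$, so we can choose one of the former that does not occur there. The corresponding coordinate of $\Phi$ maps $\Bir_\kk(\p^n)$ onto $\Z/2$, and its kernel is the required subgroup.\qed

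\end{document}
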